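\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\newcommand{\eps}{\varepsilon}\newcommand{\dd}{\mathrm{d}}\newcommand{\1}{\mathbf{1}}
\newcommand{\bE}{\mathbb{E}}\newcommand{\bP}{\mathbb{P}}\newcommand{\bR}{\mathbb{R}}\newcommand{\bN}{\mathbb{N}}
\newcommand{\cC}{\mathcal{C}}\newcommand{\cD}{\mathcal{D}}\newcommand{\cE}{\mathcal{E}}\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}\newcommand{\cI}{\mathcal{I}}\newcommand{\cM}{\mathcal{M}}\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}

\title{The generalised KPZ equation on fractals}
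\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
We solve systems of generalised KPZ equations with space-time white noise on compact metric measure spaces with a sub-Gaussian heat kernel, such as the Sierpi\'nski gasket and carpet. The square of the gradient is replaced by the energy measure, which on a fractal is singular with respect to the volume. For every spectral dimension below two, that is in the whole subcritical regime, Wong--Zakai approximations corrected by finitely many local counterterms converge almost surely up to an explosion time. We then recover the It\^o solution of the stochastic heat equation and the Cole--Hopf solution of the KPZ equation as such limits.
\end{abstract}
\tableofcontents

\section{Introduction}
We study the system of generalised KPZ equations
\begin{equation}\label{gkpz}
\partial_tu=\Delta u+K(u)\Gamma(u,u)+\sigma(u)\xi\,,\qquad u\colon\bR_+\times M\to\bR^m\,,
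\end{equation}
on a compact geodesic metric space $M$ of diameter one, whose distance is written $|x-y|$. The space carries a probability measure $\dd x$, giving mass comparable to $r^d$ to balls of radius $r\le1$, and a strongly local regular Dirichlet form $(\cE,\cF)$ with generator $\Delta$ and energy measure $\Gamma$. On a manifold $\Gamma(f,g)=\nabla f\cdot\nabla g\,\dd x$. The noise $\xi$ is a finite family of independent space-time white noises, $K(u)\Gamma(u,u)$ stands for $\sum_{j,k}K_{jk}(u)\Gamma(u^j,u^k)$, and $K,\sigma$ are arbitrary smooth functions. We assume that $P_t=e^{t\Delta}$ has a continuous kernel with
\begin{equation}\label{hke}
p_t(x,y)\asymp \ell_t^{-d}\exp\Big(-c\big(|x-y|/\ell_t\big)^{\beta/(\beta-1)}\Big)\,,\qquad \ell_t:=t^{1/\beta}\,,\quad t\le1\,,
\end{equation}
where $\beta\ge2$ and $c$ may differ between the two bounds, and that
\begin{equation}\label{subcritical}
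\alpha:=(\beta-d)/2>0\,.
\end{equation}
Condition \eqref{subcritical} says that the spectral dimension $2d/\beta$ is less than two. It is exactly the condition of subcriticality, since the effective strength of the noise at length $\ell$ is $\ell^\alpha$. Examples are the circle, compact metric graphs, the Vicsek set, the Sierpi\'nski gaskets of all dimensions and the planar Sierpi\'nski carpet \cite{Barlow,BB}.

On the circle, the KPZ equation was solved in \cite{H13}, see also \cite{GP}. The system \eqref{gkpz} is covered there by regularity structures \cite{H14,BHZ,CH,BCCH,BGHZ}, and the flow approach applies as well \cite{Duch,CF}. These theories use Taylor expansions in space. For $\beta>2$ the usual differential calculus is unavailable, and $\Gamma(f,f)$ is singular with respect to $\dd x$ for every $f\in\cF$ \cite{KM}. On fractals one knows how to treat certain deterministic gradient nonlinearities \cite{LQ,HM} and It\^o equations \cite{HY,BCHOTW,FSY}. Renormalised equations were reached only recently. Chen and Yang \cite{CY} solved Wick-ordered equations in the Da Prato--Debussche regime, and Yang \cite{Yang} built a first-order paracontrolled calculus for the parabolic Anderson model. The KPZ equation is left open in \cite[Sec.~1.3]{Yang}, together with the possibility of expansions of higher order. As observed there, a Cole--Hopf solution can be defined thanks to \cite{FSY}. For systems no such definition is available, and the order of expansion suggested by power counting, $\beta/\alpha$, tends to infinity as the spectral dimension tends to two.

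To give a meaning to \eqref{gkpz} we regularise the noise. Fix
\begin{equation}\label{gamma}
0<\gamma<\alpha/2\quad\text{with}\quad\beta/\gamma\notin\bN\,,\qquad\text{and put}\qquad\kappa:=\gamma\Big(1-\frac d{\beta-2\gamma}\Big)>0\,.
\end{equation}
We call \emph{dyadic} the numbers $2^{-j}$, $j\in\bN=\{0,1,\dots\}$, and $\eps$ is always dyadic. A \emph{mollifier} is a family of kernels $\pi_\eps$ with $\int\pi_\eps(x,z)\dd x=1$ and
\[
|\pi_\eps(x,z)|+\ell_\eps^\gamma\,\frac{|\pi_\eps(x,z)-\pi_\eps(x',z)|}{|x-x'|^\gamma}\le C\ell_\eps^{-d}e^{-|x-z|/\ell_\eps}\qquad\text{for }0<|x-x'|\le\ell_\eps\,.
\]
One example is $\pi_\eps=p_\eps$. We set
\[
\xi_\eps(t,x)=\frac1\eps\int_s^{s+\eps}\!\!\int_M\pi_\eps(x,z)\,\xi(\dd r,\dd z)\,,\qquad t\in[s,s+\eps)\,,\quad s\in\eps\bN\,,
\]
and consider the mild solution of
\begin{equation}\label{approx}
\partial_tu^\eps=\Delta u^\eps+K(u^\eps)\Gamma(u^\eps,u^\eps)+\sigma(u^\eps)\xi_\eps+\cC_\eps(u^\eps)\,,\qquad u^\eps_0=u_0\,.
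\end{equation}
Since $M$ need not have any symmetry, we let the counterterm $\cC_\eps$ depend on the position and contain a transport term. A \emph{vector field} is a linear map $J$ from $\cF$ to signed measures such that, for some finite measure $\nu$,
\begin{equation}\label{vf}
|Jf|(A)\le\nu(A)^{1/2}\,\Gamma(f,f)(A)^{1/2}\qquad\text{for all Borel sets }A\,.
\end{equation}
This is the analogue of $f\mapsto b\cdot\nabla f\,\dd x$ with $b\in L^2$; compare \cite{CS}. A \emph{local term} is a finite sum
\begin{equation}\label{local}
\cC(u)=\sum_\iota\Upsilon_\iota(u)\,(c_\iota\,\dd x+J_\iota u)\,,
\end{equation}
where the $\Upsilon_\iota$ are smooth, the $c_\iota\colon M\to\bR^m$ are bounded, and the $J_\iota$ are matrices of vector fields. We write $\|\cdot\|$ for the norm of $C^\gamma=C^\gamma(M,\bR^m)$.

\begin{theorem}[Local well-posedness]\label{main}
There are finitely many polynomials $\Upsilon_\iota$ in $K$, $\sigma$ and their derivatives, and for each mollifier there are deterministic, time-independent local terms $\cC_\eps$ built on these $\Upsilon_\iota$, with the following property. For every $u_0\in C^\gamma$ there exist a random time $\zeta>0$ and an adapted process $(u_t)_{t<\zeta}$, neither depending on the mollifier, such that:
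\begin{itemize}
\item[(a)] Almost surely, $\sup_{s\le t}\|u^\eps_s-u_s\|=O(\eps^b)$ for every $t<\zeta$, where $b>0$ is deterministic. If $\zeta<\infty$, then $\sup_{t<\zeta}\|u_t\|=\infty$.
\item[(b)] Let $R,p<\infty$ and let $\tau$ be dyadic. On the event $\{\tau<\zeta,\ \sup_{s\le\tau}\|u_s\|<R\}$,
\[
u_\tau=P_\tau u_0+\int_0^\tau P_{\tau-s}\big[K(P_su_0)\Gamma(P_su_0,P_su_0)\,\dd s+\sigma(P_su_0)\xi(\dd s)\big]+O(\ell_\tau^{2\gamma+\kappa})\,,
\]
the error being measured in $L^p(\Omega;C(M))$, uniformly in $\tau$ and $u_0$.
\end{itemize}
\end{theorem}

\begin{theorem}[Identification]\label{ident}\leavevmode
\begin{itemize}
\item[(a)] If $K=0$, then $u$ is the It\^o solution of $\partial_tu=\Delta u+\sigma(u)\xi$ on $[0,\zeta)$.
\item[(b)] For each mollifier there are deterministic functions $c_\eps\in C(M)$ such that, for every $h_0\in C^\gamma$, the solutions of the scalar equation
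\[
\partial_th^\eps=\Delta h^\eps+\Gamma(h^\eps,h^\eps)+\xi_\eps-c_\eps\,,\qquad h^\eps_0=h_0\,,
\]
converge almost surely in $C^\gamma$, locally uniformly on $[0,\infty)$, to $\log Z$. Here $Z$ is the It\^o solution of $\partial_tZ=\Delta Z+Z\xi$ with $Z_0=e^{h_0}$.
\end{itemize}
\end{theorem}

\begin{remark}
The two explicit terms in Theorem \ref{main}(b) have natural sizes $\ell_\tau^{2\gamma}$ and $\ell_\tau^\alpha$. For $\gamma$ close to $\alpha/2$ the error is smaller than both, so the renormalisation removes neither the nonlinearity nor the noise. As usual, the limit depends on the finite part of the counterterms. Ours is fixed by $\gamma$ and the recursion \eqref{counter}, and we do not claim that it uses as few terms as possible. Theorem \ref{ident}(a) is the counterpart on $M$ of the Wong--Zakai theorem of Hairer and Pardoux \cite{HP}.
\end{remark}

We expand the \emph{flow} of \eqref{approx} in powers of its right-hand side, and recover the solution from a truncated expansion. This follows Davie's approach to rough differential equations \cite{Davie}; see also \cite{GT}. The fluctuations of the coefficients are bounded inductively by the Gaussian Poincar\'e inequality, an idea from \cite{LOTT,HS}. Their expectations are decomposed over scales, and the local part of each scale is subtracted, as in \cite{Kup,Duch}.

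The last step meets an obstacle caused by the singularity of $\Gamma$. Energy concentrates on few balls, so a vector field has no definite scaling exponent in uniform norms, and one cannot decide from such norms whether it should be subtracted. We therefore bound the $n$-th coefficient by a \emph{function} on $M$, which is controlled in $L^{q_n}$ with $q_n$ decreasing in $n$. A sharp dichotomy reappears: vector fields are subtracted when $q_n>2$, and functions when $q_n>1$. Integrability exponents that depend on the order are used for other purposes in \cite{FS,BH}.

Section \ref{sec:prelim} collects estimates on the heat semigroup, and Section \ref{sec:calc} contains the deterministic core of the proof. In Section \ref{sec:flow} we define the counterterms and bound the expansion. Theorems \ref{main} and \ref{ident} are proved in Sections \ref{sec:conv} and \ref{sec:ident}.

\section{H\"older spaces and energy measures}\label{sec:prelim}
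Constants in $\lesssim$ never depend on $\eps$, on scales, or on points of space-time. We suppress vector indices and write
\[
\Gamma(f)=\Gamma(f,f)\,,\qquad e_\ell f(x)=\ell^\alpha\,\Gamma(f)(B(x,\ell))^{1/2}\,,\qquad g_\ell^z(x)=g_\ell(x,z)=\ell^{-d}e^{-|x-z|/\ell}\,.
\]
The energy measure satisfies the Cauchy--Schwarz inequality and the Leibniz and chain rules \cite[Sec.~3.2]{FOT}. We use three known consequences of \eqref{hke}. First, by \cite{Davies}, for all $j\ge0$ and $\Lambda>0$,
\begin{equation}\label{dt}
|\partial_t^jp_t(x,y)|\lesssim t^{-j}\ell_t^{-d}e^{-\Lambda|x-y|/\ell_t}\,,\qquad t\le1\,.
\end{equation}
Second, $\inf_a\int_{B(x,r)}|f-a|^2\lesssim r^\beta\,\Gamma(f)(B(x,Cr))$ for $f\in\cF$. Third, there is $\chi\in\cF$ with values in $[0,1]$, equal to one on $B(x,r)$ and supported in $B(x,2r)$, such that $\cE(\chi,\chi)\lesssim r^{d-\beta}$. For the last two facts see \cite{GHL} and \cite[Sec.~3]{KM}.

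Comparing the averages of $f$ over shrinking balls, the second fact and \eqref{subcritical} give
\begin{equation}\label{morrey}
|f(x)-f(y)|\lesssim|x-y|^\alpha\,\Gamma(f)(B(x,C|x-y|))^{1/2}\,.
\end{equation}
The third fact and the identity $\int\chi^2\dd\Gamma(f)=-\int\chi^2f\Delta f-2\int\chi f\,\dd\Gamma(\chi,f)$ give $e_\ell f(x)\lesssim\sup_{B(x,2\ell)}(|f|+\ell^\beta|\Delta f|)$. Hence
\begin{equation}\label{ep}
e_{\ell_t}\big(\partial_t^jp_t(\cdot,y)\big)(x)\lesssim t^{-j}\ell_t^{-d}e^{-\Lambda|x-y|/\ell_t}\,.
\end{equation}

An \emph{$\ell$-weight} is a positive function with $\rho(x)\le Ce^{C|x-y|/\ell}\rho(y)$. Our estimates depend on a weight only through $C$. An $\ell$-weight is also a weight at every smaller scale. For $0<\theta\le\alpha$ we set
\begin{gather*}
|f|_\rho=\sup\frac{|f|}\rho\,,\qquad[f]_{\theta,\rho}=\sup_{x\ne y}\frac{|f(x)-f(y)|}{|x-y|^\theta(\rho(x)+\rho(y))}\,,\\
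\|f\|_\rho=|f|_\rho+[f]_{\gamma,\rho}\,,\qquad|f|_{\theta,\ell,\rho}=|f|_\rho+\ell^\theta[f]_{\theta,\rho}\,.
\end{gather*}
Up to a constant, both norms are submultiplicative, the weights being multiplied. This follows from $\min(\rho(x)\rho'(y),\rho(y)\rho'(x))\le\rho\rho'(x)+\rho\rho'(y)$. For $\gamma\le\theta\le\alpha$, $\ell\le1$ and an $\ell$-weight $\rho$, the definitions and \eqref{morrey} give
\begin{equation}\label{norms}
\ell^\gamma\|f\|_\rho\lesssim|f|_{\theta,\ell,\rho}\lesssim|f|_\rho+|e_\ell f|_\rho\,.
\end{equation}

\begin{lemma}\label{heat}
Let $\rho$ be an $L$-weight, $\ell_t\le L\le1$ and $\gamma\le\theta\le\alpha$.
\begin{itemize}
\item[(i)] $|P_tf-f|+t|\Delta P_tf|+e_{\ell_t}(P_tf)+e_{\ell_t}(t\Delta P_tf)\lesssim\ell_t^\theta\,\rho\,[f]_{\theta,\rho}$.
\item[(ii)] $|P_tf|_{\theta,\ell_t,\rho}\lesssim|f|_\rho$ and $[P_tf]_{\theta,\rho}\lesssim[f]_{\theta,\rho}$.
\item[(iii)] Let $\ell\le L$, $\max(\ell,\ell_t)\asymp L$ and $|f|_{\theta,\ell,\rho g_\ell^z}\le1$. Then $|P_tf|_{\theta,L,\rho g_L^z}\lesssim1$. If also $|\int f|\lesssim\ell^\gamma\rho(z)$, the bound improves to $(\ell/L)^\gamma$.
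\end{itemize}
\end{lemma}
\begin{proof}
For (i) at a point $x$, integrate \eqref{dt} and \eqref{ep} against $|f-f(x)|$, taking $\Lambda$ large enough to absorb the weight. Integrating against $|f|$ and using \eqref{norms} gives the first bound in (ii). The second follows from (i), directly if $|x-y|\ge\ell_t$ and through \eqref{morrey} otherwise.

If $L/\ell$ is bounded, (iii) follows from (ii). If it is large, then $\ell_t\asymp L$ and $|P_{t/2}f(x)|\lesssim\rho(x)\int g_L(x,y)g_\ell(y,z)\dd y\lesssim\rho g_L^z(x)$. We conclude by applying $P_{t/2}$ and (ii). For the improvement, write
\[
P_{t/2}f(x)=p_{t/2}(x,z)\int f+\int\big(p_{t/2}(x,y)-p_{t/2}(x,z)\big)f(y)\,\dd y\,.
\]
By \eqref{ep} and \eqref{norms}, the difference of kernels multiplied by $\rho(y)$ is bounded by a constant times $(|y-z|/L)^\gamma e^{C|y-z|/L}\rho g_L^z(x)$. Integration against $g_\ell^z$ yields the factor $(\ell/L)^\gamma$.
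\end{proof}

We now grade the weights. For $n\ge1$ define $q_n\in(0,\infty]$ by
\begin{equation}\label{qn}
\frac1{q_n}=\frac{(n-1)\gamma}{\beta-2\gamma}\,.
\end{equation}
By \eqref{gamma}, no $q_n$ equals $1$ or $2$.
\begin{definition}
An $\ell$-weight $\Sigma$ has \emph{order $n\ge1$} if $\|\Sigma\|_{L^{q_n}(M)}\lesssim\ell^{n\gamma}$. It has order $0$ if $\Sigma\lesssim1$.
\end{definition}
Orders add under multiplication, by H\"older's inequality and $1/q_n+1/q_{n'}\le1/q_{n+n'}$. A sum of weights of order $n$ with geometrically decaying coefficients has order $n$, also when $q_n<1$. To pass to a larger scale we use the $L$-weight $\cM_L\Sigma(x)=\sup_ye^{-|x-y|/(8L)}\Sigma(y)$.

\begin{lemma}\label{weights}
Let $(x_i)$ be a maximal $\ell$-separated set.
\begin{itemize}
\item[(i)] Let $\Sigma$ be an $\ell$-weight of order $n\ge1$. Then $\Sigma\lesssim\ell^{\gamma+(n-1)\kappa}\le\ell^{n\kappa}$, and for $L\ge\ell$ the $L$-weight $(L/\ell)^{\gamma+(n-1)\kappa}\cM_L\Sigma$ has order $n$.
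\item[(ii)] Let $\nu$ be a finite measure. If $L\le\ell$ and $q\ge1$, or if $L\ge\ell$ and $q\le1$, then
\[
\int\Big(\int e^{-|x-y|/L}\nu(\dd y)\Big)^q\dd x\lesssim L^d\sum_i\nu(B(x_i,\ell))^q\,.
\]
\end{itemize}
\end{lemma}
\begin{proof}
We have $\|\Sigma\|_{L^q}^q\asymp\ell^d\sum_i\Sigma(x_i)^q$ and $\|\cM_L\Sigma\|_{L^q}^q\lesssim L^d\sum_i\Sigma(x_i)^q$, with the obvious change for $q=\infty$. Since $n\gamma-d/q_n=\gamma+(n-1)\kappa$, this proves (i). For $L=\ell$, (ii) follows from H\"older's inequality if $q\ge1$ and from subadditivity of $r\mapsto r^q$ if $q\le1$. In general, the sum at scale $L$ is bounded by a constant times the sum at scale $\ell$. Indeed the balls have bounded overlap, and $r\mapsto r^q$ is superadditive in the first case and subadditive in the second.
\end{proof}

Finally we recall two probabilistic tools. We write $\|\cdot\|_p$ for the norm of $L^p(\Omega)$, $p\ge2$, and $\cD$ for the Malliavin derivative with respect to $\xi$. The Gaussian Poincar\'e inequality in $L^p$ \cite{Pisier} and Minkowski's inequality give
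\begin{equation}\label{poincare}
\|Y-\bE Y\|_p^2\lesssim\iint\|\cD_{r,z}Y\|_p^2\,\dd z\,\dd r\,.
\end{equation}
Next let $\rho$ be an $L$-weight, and let $Y$ be a continuous random field with $\|Y(x)\|_p\le\rho(x)$ and $\|Y(x)-Y(x')\|_p\le(|x-x'|/L)^{\theta'}\rho(x)$ for $|x-x'|\le L$. Kolmogorov's criterion on each of $O(L^{-d})$ balls gives
\begin{equation}\label{kolmogorov}
\big\||Y|_{\theta,L,\rho}\big\|_p\lesssim L^{-d/p}\,,\qquad\theta<\theta'-d/p\,.
\end{equation}

\section{Calculus on functionals}\label{sec:calc}
\subsection{The size of a functional}
A \emph{functional} is a smooth, possibly random, map $F\colon C^\gamma\to C^\gamma$. Weights are always deterministic.
\begin{definition}\label{size}
Let $\Sigma$ be an $\ell$-weight. A functional has \emph{size $\Sigma$ at scale $\ell$} if, for all $k\ge0$, $p<\infty$, $\theta\in[\gamma,2\gamma)$ and all $\ell$-weights $\rho_1,\dots,\rho_k$ with product $\rho$,
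\[
\big\|\,|D^kF(\phi)[w_1,\dots,w_k]|_{\theta,\ell,\Sigma\rho}\big\|_p\lesssim\ell^\gamma\prod_i\|w_i\|_{\rho_i}\,,
\]
uniformly for $\phi$ in bounded sets. It has \emph{order $n$} at that scale if $\Sigma$ can be taken of order $n$.
\end{definition}
The arbitrary weights $\rho_i$ express that $F$ is almost local at scale $\ell$.

\begin{lemma}\label{rules}
Let $F_i$ have size $\Sigma_i$ at scale $\ell$, for $0\le i\le j$.
\begin{itemize}
\item[(i)] If $F_0$ is independent of $(F_1,\dots,F_j)$ and $\ell_s\le\ell$, then $\phi\mapsto D^jF_0(P_s\phi)[F_1(\phi),\dots,F_j(\phi)]$ has size $\prod_i\Sigma_i$ at scale $\ell$.
\item[(ii)] If $\ell,\ell_s,\ell_t\le L$, then $P_tF_0(P_s\,\cdot)$ has size $(L/\ell)^\gamma\cM_L\Sigma_0$ at scale $L$.
\end{itemize}
\end{lemma}
\begin{proof}
For (i), differentiate and condition on $F_1,\dots,F_j$. By \eqref{norms}, a derivative of $F_i$ in normalised directions has bounded moments in the norm $\|\cdot\|_{\Sigma_i\rho'}$, where $\rho'$ is the product of the weights of those directions. Apply Definition \ref{size} to $F_0$, and then H\"older's inequality. For (ii), use Lemma \ref{heat}(ii) and $|f|_{\theta,L,\rho\cM_L\Sigma}\le(L/\ell)^{2\gamma}|f|_{\theta,\ell,\rho\Sigma}$.
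\end{proof}

\subsection{Convolution with the heat kernel}
A local term \eqref{local} has \emph{size $\Sigma$ at scale $L$} if, for all $x$ and all Borel sets $A\subset B(x,L)$,
\begin{equation}\label{localsize}
\int_A|c_\iota|\lesssim L^{\gamma-2\alpha}\Sigma(x)\,,\qquad|J_\iota f|(A)\lesssim L^{-\alpha}\Sigma(x)\,\Gamma(f)(A)^{1/2}\,.
\end{equation}
Its order is defined as before. For $T\le1$ and $L=\ell_T$, let $X_\rho$ be the space of measurable $v\colon(0,T]\to\cF$ with finite norm
\[
\|v\|_{X_\rho}=\sup_{t\le T}\big(\|v_t\|_\rho+\ell_t^{-\gamma}|e_{\ell_t}v_t|_\rho\big)\,.
\]
By Lemma \ref{heat}, $\|P_\cdot w\|_{X_\rho}\lesssim\|w\|_\rho$ for every $L$-weight $\rho$.

\begin{lemma}\label{duhamel}
Let $\cN$ be a local term, possibly depending on time, of size $\Sigma$ at scale $L$, or let $\cN(v)=K(v)\Gamma(v,v)$ and $\Sigma=L^\gamma$. Then $\cI\cN(v)_t:=\int_0^tP_{t-s}\cN(v_s)\dd s$ is a smooth map of $X_1$ to itself. For $L$-weights $\rho_i$ with product $\rho$, the derivative $Y=D^k(\cI\cN)(v)[w_1,\dots,w_k]$ satisfies, uniformly for $v$ in bounded sets,
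\[
\|Y\|_{X_{\Sigma\rho}}+L^{-\gamma}\sup_{t\le T}|Y_t|_{2\gamma,L,\Sigma\rho}\lesssim\prod_i\|w_i\|_{X_{\rho_i}}\,.
\]
\end{lemma}
\begin{proof}
Normalise the $w_i$, and let $\mu_s$ be the corresponding derivative of the measure $\cN(v_s)$. Consider its variation on $B(x,\ell_s)$. The quadratic term contributes at most a constant times $\ell_s^{2\gamma-2\alpha}\rho(x)$, the functions $c_\iota$ at most $L^{\gamma-2\alpha}\Sigma\rho(x)$, and the vector fields at most $L^{-\alpha}\ell_s^{\gamma-\alpha}\Sigma\rho(x)$. Each is bounded by $L^{-\gamma}\ell_s^{2\gamma-2\alpha}\Sigma\rho(x)$. By covering, for $s<t$,
\[
|\mu_s|(B(x,\ell_t))\lesssim L^{-\gamma}\ell_t^d\,\ell_s^{2\gamma}s^{-1}\,\Sigma\rho(x)\,.
\]
From \eqref{dt} and \eqref{ep} we get
\[
p_{t-s}(x,y)+e_{\ell_t}(p_{t-s}(\cdot,y))(x)\lesssim(\ell_t/\ell_{t-s})^\alpha\,\ell_{t-s}^{-d}\,e^{-\Lambda|x-y|/\ell_t}\,.
\]
Since $d+\alpha<\beta$, it follows that
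\[
|Y_t|+e_{\ell_t}Y_t\lesssim L^{-\gamma}\Sigma\rho\int_0^t(\ell_t/\ell_{t-s})^{d+\alpha}\ell_s^{2\gamma}\,\frac{\dd s}s\lesssim L^{-\gamma}\ell_t^{2\gamma}\,\Sigma\rho\,.
\]
Now use \eqref{norms} at scale $\ell_t$ with $\theta=\gamma$ and $\theta=2\gamma$. Applied to Taylor remainders, the same bound proves smoothness.
\end{proof}

In particular, if $\cC$ has size $\Sigma$ at scale $\ell_T$, then so does the functional
\[
\cI_T\cC(\phi):=\int_0^TP_{T-s}\,\cC(P_s\phi)\,\dd s\,.
\]
Any fixed local term has size $O(L^\alpha)$. Therefore \eqref{approx} has a unique local mild solution in $X_1$, by the contraction principle. It can be restarted at any time, and it continues as long as its $C^\gamma$ norm stays bounded. After a blow-up we set this norm to $+\infty$.

\subsection{The local part of a functional}\label{sec:loc}
Let $\ell=\ell_\tau$. For $f\in\cF$ and $x\in M$ put
\[
f^x=f-f(x)\,,\qquad o_\ell f(x)=\Big(\ell^\beta\int g_\ell(x,y)\,\Gamma(f)(\dd y)\Big)^{1/2}.
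\]
We have $\Gamma(f)(B(y,r))\le\ell^{-2\alpha}e^{(|x-y|+r)/\ell}o_\ell f(x)^2$. Thus \eqref{morrey} provides a constant $C_0$ such that
\begin{equation}\label{osc}
|f^x|_{\gamma,\ell,\rho_x}\lesssim o_\ell f(x)\,,\qquad\rho_x:=e^{C_0|x-\cdot|/\ell}\,.
\end{equation}

Let $F$ be a deterministic functional of size $\Sigma$ at scale $\ell$. Suppose that at constant functions $a\in\bR^m$,
\begin{equation}\label{finite}
F(a)=\sum_\iota\Upsilon_\iota(a)\,c_\iota\,,\qquad DF(a)=\sum_\iota\Upsilon_\iota(a)\,A_\iota\,,
\end{equation}
for a fixed finite family of linearly independent smooth functions $\Upsilon_\iota$. The functions $c_\iota$ and the operators $A_\iota$ are then fixed linear combinations of finitely many values of $F$ and $DF$. By Definition \ref{size} and \eqref{osc},
\begin{equation}\label{cA}
|c_\iota|\lesssim\ell^\gamma\Sigma\,,\qquad|A_\iota[f^x](x)|\lesssim\Sigma(x)\,o_\ell f(x)\,.
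\end{equation}
The map $f\mapsto o_\ell f(x)$ is a Hilbert norm on $\cF$ modulo constants. Hence there is a unique $b_x$ in that space, depending continuously on $x$, with
\[
A_\iota[f^x](x)=\tau\int g_\ell(x,y)\,\Gamma(b_x,f)(\dd y)\,,\qquad o_\ell b_x(x)\lesssim\Sigma(x)\,.
\]
Integrating over $x$ instead of $y$, we define
\[
J_\iota f(\dd y)=\tau\int g_\ell(x,y)\,\Gamma(b_x,f)(\dd y)\,\dd x\,.
\]
By Cauchy--Schwarz, $J_\iota$ satisfies \eqref{vf} with $\nu(\dd y)=C\tau^2\int e^{-|x-y|/(2\ell)}g_\ell(x,y)\Gamma(b_x)(\dd y)\dd x$, and
\begin{equation}\label{nu}
\nu(B(z,\ell))\lesssim\tau\int e^{-|x-z|/(2\ell)}\Sigma(x)^2\dd x\lesssim\tau\ell^d\,\cM_\ell\Sigma(z)^2\,.
\end{equation}
The \emph{local parts} of $F$ at time scale $\tau$ are
\[
F^\circ(u)=\frac1\tau\sum_\iota\Upsilon_\iota(u)\,c_\iota\,\dd x\,,\qquad F^\nabla(u)=\frac1\tau\sum_\iota\Upsilon_\iota(u)\,J_\iota u\,.
\]
They are linear in $F$. By \eqref{cA} and \eqref{nu} they have size $\cM_\ell\Sigma$ at scale $\ell$. Their size at other scales obeys the dichotomy announced in the introduction.

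\begin{lemma}\label{dichotomy}
Let $F$ have order $n\ge2$ at scale $\ell$. There is $\delta>0$, depending only on $n$ and the exponents, such that $\max(L/\ell,\ell/L)^\delta F^\circ$ has order $n$ at scale $L$ whenever
\[
L\le\ell\ \text{ and }\ q_n>1\,,\qquad\text{or}\qquad L\ge\ell\ \text{ and }\ q_n<1\,.
\]
The same holds for $F^\nabla$, with the threshold $1$ replaced by $2$.
\end{lemma}
\begin{proof}
Write $q=q_n$. By \eqref{localsize}, the two terms have at scale $L$ the sizes
\[
\Sigma^\circ(x)=\frac{L^{2\alpha-\gamma}}\tau\int e^{-|x-y|/L}|c_\iota(y)|\,\dd y\,,\qquad\Sigma^\nabla(x)=\frac{L^\alpha}\tau\Big(\int e^{-|x-y|/L}\nu(\dd y)\Big)^{1/2},
\]
summed over $\iota$. Apply Lemma \ref{weights}(ii) with exponents $q$ and $q/2$ respectively. Together with \eqref{cA} and \eqref{nu}, it gives
\[
\|\Sigma^\circ\|_{L^q}\lesssim(L/\ell)^{2\alpha-\gamma+d/q}\,\ell^{n\gamma}\,,\qquad\|\Sigma^\nabla\|_{L^q}\lesssim(L/\ell)^{\alpha+d/q}\,\ell^{n\gamma}\,.
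\]
The claim follows because, by \eqref{qn},
\[
2\alpha-\gamma+\tfrac dq-n\gamma=2(\alpha-\gamma)\big(1-\tfrac1q\big)\,,\qquad\alpha+\tfrac dq-n\gamma=2(\alpha-\gamma)\big(\tfrac12-\tfrac1q\big)\,.\qedhere
\]
\end{proof}

\subsection{A sewing estimate}
For a multiple $T\le1$ of $\tau$, set
\[
\cS_{\tau,T}F(\phi)=\sum_{s\in\tau\bN,\ s<T}P_{T-\tau-s}F(P_s\phi)\,.
\]
Once the local parts are removed, this whole sum obeys the bound that Lemma \ref{rules}(ii) gives for a single summand.

\begin{proposition}\label{sewing}
Let $F$ be as in Section \ref{sec:loc} and $L=\ell_T$. Then $\cS_{\tau,T}F-\cI_T(F^\circ+F^\nabla)$ has size $(L/\ell)^\gamma\cM_L\Sigma$ at scale $L$.
\end{proposition}
\begin{proof}
Replace $\Sigma$ by $\cM_L\Sigma$. Put $\cC=F^\circ+F^\nabla$ and $E=F-\cI_\tau\cC$, so that $E$ has size $\Sigma$ at scale $\ell$. We must estimate $\sum_sP_tE(P_s\,\cdot)$, where $t=T-\tau-s$. Fix $\phi$ and directions $w_1,\dots,w_k$ with $\|w_i\|_{\rho_i}\le1$, for $L$-weights $\rho_i$ with product $\rho$. By Lemma \ref{rules}(ii) we may discard the boundedly many terms with $\min(s,t)<C_1\tau$, where $C_1$ is large.

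Fix one of the remaining terms and a point $x_0$. Let $\psi=p_{t/2}(x_0,\cdot)$ and $\omega=g_{\ell_t}^{x_0}$. A superscript $(k)$ denotes the derivative at $P_s\phi$ in the directions $P_sw_i$. The letters $f,f'$ stand for any of $P_s\phi,P_sw_1,\dots,P_sw_k$, and $\rho_f$ is the corresponding weight among $1,\rho_1,\dots,\rho_k$. By homogeneity we normalise $\Sigma\rho(x_0)=1$. Covering $M$ by balls and using \eqref{dt}, \eqref{ep} and Lemma \ref{heat}(i), we obtain
\begin{equation}\label{basic}
\begin{gathered}
\Sigma\rho\,(|\psi|+t|\Delta\psi|)\lesssim\omega\,,\qquad\int(\Sigma\rho)^2\omega^{-1}\,\dd\Gamma(\psi)\lesssim\frac1t\,,\\
\int\omega\rho_f^{-2}\,\dd\big(\Gamma(f)+\Gamma(s\Delta f)\big)\lesssim Q:=\Big(\frac L{\ell_t}\Big)^d\,\frac{\ell_s^{2\gamma}}s\,.
\end{gathered}
\end{equation}
These bounds persist when $P_r$, $r\le\tau$, is applied to $\psi$ or $f$. For $C_1$ large, the weights $V$ used below vary slowly at any given scale $\ell'\asymp\ell$, so Fubini's theorem gives
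\begin{equation}\label{fubini}
\int V\,(o_{\ell'}H)^2\,\dd x\lesssim\tau\int V\,\dd\Gamma(H)\,,\qquad H\in\cF\,.
\end{equation}
We claim that
\begin{equation}\label{claim}
|\langle\psi,E^{(k)}\rangle|\lesssim\tau\,(\ell^{-\gamma}Q+\ell^\gamma/t)\,.
\end{equation}
The bracket on the right dominates $Q$ and $(Q/t)^{1/2}$. It also dominates $(Q/s)^{1/2}$, because $1/s\le\ell^{-2\gamma}Q$. We prove \eqref{claim} in three steps.

\emph{Step 1: expansion around a constant.} Let $\bar F(\phi)(x)=F(a)(x)+DF(a)[\phi^x](x)$ with $a=\phi(x)$. Then
\[
(F-\bar F)(\phi)(x)=\int_0^1(1-r)\,D^2F(\phi(x)+r\phi^x)[\phi^x,\phi^x](x)\,\dd r\,.
\]
After differentiation, every term has two arguments of the form $f^x,(f')^x$. Its other arguments have the form $f(x)+rf^x$, with $\|f(x)+rf^x\|_{\rho_x}\lesssim\rho_f(x)$. Definition \ref{size} and \eqref{osc} thus give
\[
|(F-\bar F)^{(k)}|\lesssim\ell^{-\gamma}\,\Sigma\rho\sum_f(o_\ell f/\rho_f)^2\,.
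\]
By \eqref{basic} and \eqref{fubini}, its pairing with $\psi$ is $O(\tau\ell^{-\gamma}Q)$.

\emph{Step 2: moving the test function.} The pairing $\langle\psi,(\bar F-\tau\cC)^{(k)}\rangle$ is a sum of terms
\begin{equation}\label{move}
\int H(x)A_\iota[f^x](x)\,\dd x-\int H\,\dd J_\iota f=\tau\iint(H(x)-H(y))\,g_\ell(x,y)\,\Gamma(b_x,f)(\dd y)\,\dd x\,.
\end{equation}
Here $H$ is the product of $\psi$, a derivative of $\Upsilon_\iota$ at $P_s\phi$, and the directions other than $f$. Using \eqref{osc} at scale $\ell'=4C_0\ell$, we have $|H(x)-H(y)|\lesssim e^{|x-y|/(4\ell)}o_{\ell'}H(x)$. By Cauchy--Schwarz and \eqref{fubini}, the term \eqref{move} is therefore bounded by a constant times
\[
\int\Sigma\;o_{\ell'}H\;o_{2\ell}f\,\dd x\lesssim\tau\Big(\int\Sigma^2\rho_f^2\,\omega^{-1}\,\dd\Gamma(H)\Big)^{1/2}Q^{1/2}\lesssim\tau\,(1/t+Q)^{1/2}Q^{1/2}\,.
\]
The last inequality uses the Leibniz and chain rules and \eqref{basic}.

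\emph{Step 3: shifting the times.} It remains to compare $\tau\cC$ with $\cI_\tau\cC$. For $r,r'\le\tau$, let $G(r,r')$ be the pairing $\langle P_r\psi,\tau\cC^{(k)}\rangle$ with $s$ replaced by $s+r'$. The difference to be bounded is $G(0,0)-\tau^{-1}\int_0^\tau G(\tau-r,r)\dd r$. By \eqref{nu}, $\int\omega\Sigma^{-2}\dd\nu\lesssim\tau$. Hence \eqref{vf}, \eqref{cA}, \eqref{basic} and Lemma \ref{heat}(i) give
\[
|\partial_rG|+|\partial_{r'}G|\lesssim\ell^\gamma\Big(\frac1t+\frac{\ell_s^\gamma}s\Big)+(\tau Q)^{1/2}\Big(\frac1t+\frac1s\Big)\lesssim\ell^{-\gamma}Q+\frac{\ell^\gamma}t\,.
\]
This completes the proof of \eqref{claim}.

As $x_0$ was arbitrary, \eqref{claim} is a bound on $|P_{t/2}E^{(k)}|_{\Sigma\rho}$. Applying $P_{t/2}$ once more and using Lemma \ref{heat}(ii), we find
\[
\sum_s|P_tE^{(k)}|_{\theta,L,\Sigma\rho}\lesssim\sum_s\tau\Big(\frac L{\ell_t}\Big)^\theta\Big(\ell^{-\gamma}Q+\frac{\ell^\gamma}t\Big)\lesssim\ell^{-\gamma}L^{2\gamma}+\ell^\gamma\Big(\frac L\ell\Big)^\theta\lesssim L^\gamma\Big(\frac L\ell\Big)^\gamma,
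\]
since $d+\theta<\beta$ and $\theta<2\gamma$.
\end{proof}

\section{The renormalised flow}\label{sec:flow}
\subsection{Construction of the counterterms}
We insert a parameter $\lambda$ and consider
\begin{equation}\label{lambda}
\partial_tv=\Delta v+\sum_{n\ge1}\lambda^n\cN^n(v)\,,\qquad v_s=\phi\,,\qquad\cN^1(v)=K(v)\Gamma(v,v)+\sigma(v)\xi_\eps\,.
\end{equation}
For $n\ge2$, $\cN^n=\cC^n$ is a deterministic, time-independent local term to be chosen, and only finitely many of these will be nonzero. By Lemma \ref{duhamel}, the solution exists on $[s,s+1]$ for small $\lambda$ and is smooth in $(\lambda,\phi)$. Its Taylor coefficients at $\lambda=0$ are $v^0=P_{\cdot-s}\phi$ and
\begin{equation}\label{picard}
v^n=\sum_{j\ge0}\frac1{j!}\sum_{n_0+\dots+n_j=n}D^j(\cI\cN^{n_0})(v^0)[v^{n_1},\dots,v^{n_j}]\,,
\end{equation}
where all $n_i\ge1$. We write $\Phi^n_{s,t}(\phi)=v^n_t$. This functional is a polynomial in $\xi_\eps$. For $s,t\in\eps\bN$ it depends only on the noise in $[s,t]$, and its law depends only on $t-s$. The flow property of \eqref{lambda} gives, for $n\ge1$ and $s\le r\le t$,
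\begin{equation}\label{chen}
\begin{gathered}
\Phi^n_{s,t}=P_{t-r}\Phi^n_{s,r}+\Phi^n_{r,t}\circ P_{r-s}+\Psi^n_{s,r,t}\,,\\
\Psi^n_{s,r,t}(\phi):=\sum_{j\ge1}\frac1{j!}\sum_{n_0+\dots+n_j=n}D^j\Phi^{n_0}_{r,t}(P_{r-s}\phi)\big[\Phi^{n_1}_{s,r}(\phi),\dots,\Phi^{n_j}_{s,r}(\phi)\big]\,,
\end{gathered}
\end{equation}
where $1\le n_i<n$ for all $i$.

We choose $\cC^n$ by induction on $n\ge2$. Put
\begin{equation}\label{Ftau}
F_\eps=\bE\Phi^n_{0,\eps}-\cI_\eps\cC^n\,,\qquad F_\tau=\bE\Psi^n_{0,\tau/2,\tau}\quad\text{for dyadic }\tau>\eps\,.
\end{equation}
These functionals involve only the $\cC^j$ with $j<n$. Since $P_ta=a$ for constants, \eqref{picard} shows inductively that $D^k\Phi^n_{s,t}(a)$ is a polynomial in the derivatives of $K$ and $\sigma$ at $a$. Its degree and the orders of these derivatives are bounded in terms of $n$ and $k$ alone. Hence the $F_\tau$ satisfy \eqref{finite} with a family $(\Upsilon_\iota)$ that does not depend on $\eps$, $\tau$ or the mollifier. Taking the local parts of $F_\tau$ at time scale $\tau$, we define
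\begin{equation}\label{counter}
\cC^n=-\sum_{\eps\le\tau\le1}\big(\1_{q_n>1}F_\tau^\circ+\1_{q_n>2}F_\tau^\nabla\big)\,,\qquad\cC_\eps=\sum_{n\ge2}\cC^n\,.
\end{equation}
Sums over $\tau$ are always dyadic. Since $\cC^n=0$ for $n>\beta/\gamma-1$, the term $\cC_\eps$ has the form stated in Theorem \ref{main}.

We will compare this scheme with a second one, marked by a tilde. It uses the same $\xi$, any mollifier, and a parameter $\tilde\eps\in\{\eps,\eps/2\}$. A functional has \emph{order $n$ with gain} at scale $\ell_T$ if it has size $(\eps/T)^\eta\Sigma$ with $\Sigma$ of order $n$. The exponent $\eta>0$ depends only on $n,d,\beta,\gamma$, and we decrease it finitely many times.

\begin{theorem}\label{model}
Let $n\ge1$ and let $T\ge\eps$ be dyadic. For $t\in\eps\bN\cap[0,T]$, the functional $\Phi^n_{0,t}$ has order $n$ at scale $\ell_T$, and $\Phi^n_{0,t}-\tilde\Phi^n_{0,t}$ has order $n$ with gain, with weights not depending on $t$. For $n\ge2$, the term $\cC^n$ has order $n$ at scale $\ell_\eps$.
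\end{theorem}

The proof is an induction on $n$, which treats fluctuations and expectations separately.

\subsection{Fluctuations}
For $s\in\eps\bN$ let $\Theta_s=\eps\,\ell_\eps^{-2\gamma}\sup_{[s,s+\eps)\times M}|\xi_\eps|$. The standard deviation of $\xi_\eps(t,x)$ is $O(\ell_\eps^\alpha/\eps)$, with the corresponding bound on increments. By \eqref{kolmogorov}, for large $p$,
\begin{equation}\label{Theta}
\|\Theta_s\|_p\lesssim\ell_\eps^{\alpha-2\gamma-d/p}\,.
\end{equation}

\begin{lemma}\label{onestep}
Suppose that $\cC^j$ has order $j$ at scale $\ell=\ell_\eps$ for $2\le j\le n$. Then, at that scale, $\Phi^n_{0,\eps}$ has order $n$, and $\cD_{r,z}\Phi^n_{0,\eps}$ has size $\ell^{-\gamma}g_\ell^z\Sigma$, where $\Sigma$ has order $n-1$ and does not depend on $(r,z)$. The same statement holds for $\tilde\cC^j$ and $\tilde\Phi^n_{0,\eps}$.
\end{lemma}
\begin{proof}
The local term $\sigma(v)\xi_\eps$ has size $\Theta_0\ell^\gamma$. The first claim follows by iterating Lemma \ref{duhamel} in \eqref{picard} and using \eqref{Theta}. The Malliavin derivative replaces one occurrence of $\xi_\eps$ by a function bounded by $C\eps^{-1}g_\ell^z$. This replaces one factor of size $\ell^\gamma$ by a factor of size $\ell^{-\gamma}g_\ell^z$. The second noise satisfies the same bounds.
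\end{proof}

Next we follow a localised perturbation over many steps.

\begin{lemma}\label{bump}
Let $n\ge0$ and assume Theorem \ref{model} for the orders $1,\dots,n$. Let $t\in\eps\bN\cap[0,1]$, let $T$ be the smallest dyadic number with $T\ge\max(t,\eps)$, and put $L=\ell_T$. Let $\rho_0,\dots,\rho_k$ be $L$-weights with product $\rho$. If $\theta\in[\gamma,2\gamma)$, $\|w_i\|_{\rho_i}\le1$ and $|f|_{\theta,\ell_\eps,\rho_0g_{\ell_\eps}^z}\le1$, then
\[
\big\|\,|D^{k+1}\Phi^n_{0,t}(\phi)[w_1,\dots,w_k,f]|_{\theta,L,\Sigma\rho g_L^z}\big\|_p\lesssim1\,,
\]
where $\Sigma$ is an $L$-weight of order $n$ depending only on $n$, $T$ and the two schemes. The bound improves to $(\eps/T)^\eta$ if $\Phi$ is replaced by $\Phi-\tilde\Phi$, and also if $|\int f|\lesssim\ell_\eps^\gamma\rho_0(z)$.
\end{lemma}
\begin{proof}
The case $n=0$ is Lemma \ref{heat}(iii). For $n\ge1$ we may assume $t\ge\eps$, and we argue by induction. For $2^i\eps\le T$ put $t_i=\min(2^i\eps,t)$ and $L_i=\ell_{2^i\eps}$. By \eqref{chen},
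\[
\Phi^n_{0,t}=\sum_iP_{t-t_i}Z_i\,,\qquad Z_0=\Phi^n_{0,\eps}\,,\quad Z_i=\Phi^n_{t_{i-1},t_i}\circ P_{t_{i-1}}+\Psi^n_{0,t_{i-1},t_i}\,.
\]
For $i\ge1$, each term of $D^{k+1}Z_i[w,f]$ is a derivative of some $\Phi^{n_0}_{t_{i-1},t_i}$ with $n_0\ge1$. The function $f$ enters through exactly one argument, of the form $W=D^{k'+1}\Phi^{n'}_{0,t_{i-1}}(\phi)[\dots,f]$ with $0\le n'<n$. By induction and \eqref{norms}, $\|W\|_{\Sigma'\rho'g^z_{L_i}}$ is $O(L_i^{-\gamma})$ in every $L^p$. Here $\Sigma'$ has order $n'$ and $\rho'$ is the product of the weights involved. The loss $L_i^{-\gamma}$ cancels the factor $L_i^\gamma$ of Definition \ref{size}. Conditioning as in Lemma \ref{rules}(i), we obtain
\begin{equation}\label{Zi}
\big\|\,|D^{k+1}Z_i[w,f]|_{\theta,L_i,\Sigma_i\rho g^z_{L_i}}\big\|_p\lesssim1
\end{equation}
with an $L_i$-weight $\Sigma_i$ of order $n$. For $i=0$ this holds with $W=f$. Now apply Lemma \ref{heat}(iii) to $P_{t-t_i}$, with the weight $\rho\cM_L\Sigma_i$. By Lemma \ref{weights}(i), $\cM_L\Sigma_i$ is at most $(L_i/L)^\gamma$ times a weight of order $n$, so we can sum over $i$.

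In the two improved cases, \eqref{Zi} holds with right-hand side $2^{-i\eta}$. For $i=0$ there is nothing to prove. For $i\ge1$, use the induction hypothesis for $W$ and, for the difference, telescope each product and use Theorem \ref{model}. If $\beta\eta<\gamma$, the sum over $i$ retains the factor $(\eps/T)^\eta$.
\end{proof}

\begin{proposition}\label{fluct}
Assume Theorem \ref{model} for all orders below $n$. Then its claims about $\Phi^n$ and $\Phi^n-\tilde\Phi^n$ hold after subtracting the expectations.
\end{proposition}
\begin{proof}
Let $L=\ell_T$ and $Y=D^k\Phi^n_{0,t}(\phi)[w_1,\dots,w_k]$ with $\|w_i\|_{\rho_i}\le1$. Let $r\in(s,s')$, where $s\in\eps\bN$ and $s'=s+\eps\le t$. For the formal series $\Phi=\sum_n\lambda^n\Phi^n$, the chain rule reads
\[
\cD_{r,z}\Phi_{0,t}(\phi)=D\Phi_{s',t}(\Phi_{0,s'}(\phi))\big[(\cD_{r,z}\Phi_{s,s'})(\Phi_{0,s}(\phi))\big]\,.
\]
Thus $\cD_{r,z}Y$ is a sum of boundedly many terms
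\begin{equation}\label{terms}
D^{j+1}\Phi^{n_0}_{s',t}(P_{s'}\phi)[Y_1,\dots,Y_j,f]\,,\qquad f=D^{j'}\cD_{r,z}\Phi^{n'}_{s,s'}(P_s\phi)[Y_{j+1},\dots,Y_{j+j'}]\,.
\end{equation}
Each $Y_i$ is a coefficient $\Phi^{n_i}_{0,s}$ or $\Phi^{n_i}_{0,s'}$, differentiated in some of the directions $w$. The orders add up to $n$. Since $n'\ge1$, all other orders are below $n$. Moreover $\cD\Phi^{n'}$ does not involve $\cC^{n'}$, so Lemma \ref{onestep} applies to it.

We bound the $Y_i$ by Theorem \ref{model} at scale $L$, and $f$ by Lemma \ref{onestep}. We then condition on the noise before $s'$ and use Lemma \ref{bump}, whose scale is $L_r\asymp\ell_{\max(t-r,\eps)}$. Lift all weights to scale $L$ by Lemma \ref{weights}(i), and sum them over the possible values of $L_r$. This gives one $L$-weight $\Sigma$ of order $n-1$ such that, for all $\theta'\in[\gamma,2\gamma)$ and all $r,z,t$,
\begin{equation}\label{malliavin}
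\big\|\,|\cD_{r,z}Y|_{\theta',L_r,\Sigma\rho g^z_{L_r}}\big\|_p\lesssim1\,.
\end{equation}
We have $\int g_{L_r}(x,z)^2\dd z\lesssim L_r^{-d}$, and $\int_0^tL_r^{-d-2\vartheta}\dd r\lesssim L^{2\alpha-2\vartheta}$ for $0\le\vartheta<\alpha$. Apply \eqref{poincare} to $Y(x)$ and to $Y(x)-Y(x')$, and then \eqref{kolmogorov} with $\theta<\theta'$. For large $p$ we obtain
\[
\big\|\,|Y-\bE Y|_{\theta,L,\Sigma\rho}\big\|_p\lesssim L^{\alpha-d/p}\le L^{2\gamma}\,.
\]
So the centred functional has size $L^\gamma\Sigma$, which is of order $n$.

For $Y-\tilde Y$ it suffices to improve \eqref{malliavin} by the factor $(\ell_\eps/L_r)^{\beta\eta}$, with $2\gamma+\beta\eta<\alpha$. We may assume that $L/\ell_\eps$ is large. Telescope \eqref{terms}. If the difference falls on some $Y_i$, use Theorem \ref{model}. If it falls on $\Phi^{n_0}$, use Lemma \ref{bump}. If it falls on $\cD\Phi^{n'}$ and $n'\ge2$, the lifting of a weight of order $n'-1$ from scale $\ell_\eps$ already provides $(\ell_\eps/L)^\gamma$.

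There remains the case $n'=1$. Then $\int f$ is an average, over $r'$ in a subinterval of $[s,s']$, of
\[
\int G_{r'}(x)\,\pi_\eps(x,z)\,\dd x\,,\qquad G_{r'}=D^{j'}\sigma(P_{r'}\phi)[P_{r'-s}Y_{j+1},\dots,P_{r'-s}Y_{j+j'}]\,.
\]
Normalise these $Y_i$, and let $\rho_0$ be the product of their weights. By Lemma \ref{heat} and $\int\pi_\eps(x,z)\dd x=1$, the integral equals $G_s(z)+O(\ell_\eps^\gamma\rho_0(z))$. The leading term is the same for both schemes. Hence the difference of the two functions $f$ satisfies the last hypothesis of Lemma \ref{bump}, which gives the required factor.
\end{proof}

\subsection{Expectations}
\begin{proof}[Proof of Theorem \ref{model}]
For $n=1$, the functional $\bE\Phi^1_{0,t}$ is the convolution of the quadratic term. It is the same for both schemes and has order one by Lemma \ref{duhamel}. Proposition \ref{fluct} completes this case.

Let $n\ge2$ and assume the theorem for lower orders. Each $F_\tau$ in \eqref{Ftau} has order $n$ at scale $\ell_\tau$. For $\tau=\eps$ this is Lemma \ref{onestep} with $\cC^n$ set to zero, and for $\tau>\eps$ it is Lemma \ref{rules}(i). By Lemma \ref{dichotomy}, $\cC^n$ has order $n$ at scale $\ell_\eps$.

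Iterating \eqref{chen} over midpoints gives $\bE\Phi^n_{0,T}=\sum_{\eps\le\tau\le T}\cS_{\tau,T}F_\tau+\cI_T\cC^n$. With \eqref{counter}, this becomes
\begin{equation}\label{mean}
\begin{split}
\bE\Phi^n_{0,T}={}&\sum_{\tau\le T}\big(\cS_{\tau,T}F_\tau-\cI_T(F_\tau^\circ+F_\tau^\nabla)\big)\\
&+\sum_{\tau\le T}\cI_T\big(\1_{q_n<1}F_\tau^\circ+\1_{q_n<2}F_\tau^\nabla\big)-\sum_{\tau>T}\cI_T\big(\1_{q_n>1}F_\tau^\circ+\1_{q_n>2}F_\tau^\nabla\big)\,.
\end{split}
\end{equation}
For some $\delta>0$, every summand has at scale $\ell_T$ a size $\min(\tau/T,T/\tau)^\delta\Sigma_\tau$ with $\Sigma_\tau$ of order $n$. In the first line this follows from Proposition \ref{sewing} and Lemma \ref{weights}(i), because $(n-1)\kappa>0$. In the second it follows from Lemmas \ref{dichotomy} and \ref{duhamel}. Hence $\bE\Phi^n_{0,T}$ has order $n$.

Set $F_\tau=0$ for $\tau<\eps$. Then $F_\tau-\tilde F_\tau$ has order $n$ with gain at scale $\ell_\tau$: trivially for $\tau\le\eps$, and by telescoping $\Psi^n$ for $\tau>\eps$. The right-hand side of \eqref{mean} is linear in $(F_\tau)$. So, for $\eta<\delta$, the difference $\bE\Phi^n_{0,T}-\bE\tilde\Phi^n_{0,T}$ has order $n$ with gain. Together with Proposition \ref{fluct}, this proves the theorem for $t=T$.

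For general $t$, write $t=\tau_1+\dots+\tau_j$ with dyadic $\tau_1>\dots>\tau_j\ge\eps$, and let $t_i$ be the partial sums. By \eqref{chen},
\[
\Phi^n_{0,t}=\sum_i\big(P_{t-t_i}\Phi^n_{t_{i-1},t_i}+\Psi^n_{t_{i-1},t_i,t}\big)\circ P_{t_{i-1}}\,.
\]
As $t-t_i<\tau_i$, the $i$-th bracket has order $n$ at scale $\ell_{\tau_i}$, with gain in the case of the difference. Its weight depends only on $\tau_i$. By Lemmas \ref{rules}(ii) and \ref{weights}(i), passing to scale $\ell_T$ produces a factor $(\tau_i/T)^{(n-1)\kappa/\beta}$. Summing over all dyadic scales, with $\beta\eta<\kappa$, finishes the proof.
\end{proof}

\section{Convergence of the solutions}\label{sec:conv}
From now on $C^\gamma$ carries the equivalent norm $\sup_{t\ge0}\|P_tf\|$, still written $\|f\|$, for which $P_t$ is a contraction. For $C^\gamma$-valued variables, $\|\cdot\|_p$ is the norm of $L^p(\Omega;C^\gamma)$. Let $(\cG_t)$ be the completed filtration of $\xi$, and let $\|\cdot\|_{p|s}$ be the essential supremum of the conditional $L^p$ norm given $\cG_s$.

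Put $a=\kappa/\beta$, fix $N\ge3/a$, and set $\Xi_{s,t}=\sum_{n=0}^N\Phi^n_{s,t}$. By Theorem \ref{model} and Lemma \ref{weights}(i), for $s<t\le s+1$ in $\eps\bN$, $n\le N$ and bounded $\phi$,
\begin{equation}\label{plain}
\big\|D^k\Phi^n_{s,t}(\phi)[w_1,\dots,w_k]\big\|_p\lesssim(t-s)^{na}\prod_i\|w_i\|\,,\qquad\big\|(\Xi_{s,t}-\tilde\Xi_{s,t})(\phi)\big\|_p\lesssim\eps^\eta\,,
\end{equation}
where we take $\eta\le a$. By independence these bounds hold conditionally for $\cG_s$-measurable arguments.

Fix $R>\|u_0\|$ and a horizon $T_0$. Constants may depend on both, and $\eps$ is small. Until the proof of Theorem \ref{main} we write $u$ for $u^\eps$. For $t\in\eps\bN$, let $E_t$ be the event that $\|u_s\|\le R$ for all $s\le t$ in $\eps\bN$ and $\Theta_s\le1$ for all $s<t$. Let $\zeta_R$ be the first time in $\eps\bN$ at which $\|u\|>R$. Finally let $\Omega_\eps=\{\Theta_s\le1\text{ for all }s\le1/\eps\}$. By \eqref{Theta}, $\bP(\Omega_\eps^c)\lesssim\eps$.

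\subsection{Local expansion and stability}
\begin{proposition}\label{davie}
For $s\in\eps\bN$ and dyadic $\tau\ge\eps$,
\begin{equation}\label{remainder}
\big\|\1_{E_{s+\tau}}\big(u_{s+\tau}-\Xi_{s,s+\tau}(u_s)\big)\big\|_{p|s}\lesssim\tau^3\,.
\end{equation}
Moreover there are variables $H_\eps$, bounded in every $L^p$, such that on $\Omega_\eps$
\begin{equation}\label{holder}
\|u_t-P_{t-s}u_s\|\le H_\eps\,(t-s+\eps)^{a/2}\qquad\text{for }s\in\eps\bN\,,\ s\le t\le\zeta_R\wedge T_0\,.
\end{equation}
\end{proposition}
\begin{proof}
Suppose $\|u_s\|\le R$ and $\Theta_s\le1$. On $[s,s+\eps]$, the maps $G_n=\eps^{-na}\cI\cN^n$ are bounded with all their derivatives on bounded sets of $X_1$, by Theorem \ref{model} and Lemmas \ref{weights}(i) and \ref{duhamel}. So for $|\lambda|\le c$ the equation $v=P_{\cdot-s}u_s+\sum_n\lambda^nG_n(v)$ has a solution with bounded derivatives in $\lambda$. At $\lambda=\eps^a$ this solution is $u$. Taylor's formula gives \eqref{remainder} for $\tau=\eps$, and also
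\begin{equation}\label{within}
\|u_t-P_{t-s}u_s\|\lesssim\eps^a\,,\qquad t\in[s,s+\eps]\,.
\end{equation}

Now let $r=s+\tau$, $t=s+2\tau$ and $V=\Xi_{s,r}(u_s)$. We work on $E_s$. By \eqref{plain}, the event $A=\{\|V\|\le R+1\}$ fails with conditional probability $O(\tau^j)$ for every $j$. On $A$, expand $\Xi_{r,t}(V)$ and $D\Xi_{r,t}(V)$ around $P_\tau u_s$ to order $N$. By \eqref{chen}, the terms of total order at most $N$ reproduce $\Xi_{s,t}$. By \eqref{plain}, the other terms and the Taylor remainders are $O(\tau^{(N+1)a})$. Thus
\begin{equation}\label{almost}
\begin{split}
\big\|\1_A\big(\Xi_{r,t}(V)-\Xi_{s,t}(u_s)\big)\big\|_{p|s}&\lesssim\tau^3\,,\\
\big\|\1_A\big(D\Xi_{r,t}(V)D\Xi_{s,r}(u_s)-D\Xi_{s,t}(u_s)\big)w\big\|_{p|s}&\lesssim\tau^3\|w\|\,.
\end{split}
\end{equation}
Let $\mathfrak r(\tau)$ be the supremum over $s$ of the left-hand side of \eqref{remainder}. On $E_t\cap A$ write
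\[
u_t-\Xi_{s,t}(u_s)=\big[u_t-\Xi_{r,t}(u_r)\big]+\big[\Xi_{r,t}(u_r)-\Xi_{r,t}(V)\big]+\big[\Xi_{r,t}(V)-\Xi_{s,t}(u_s)\big]\,.
\]
Given $\cG_r$, the middle bracket has $L^p$ norm at most $(1+C\tau^a)\|u_r-V\|$. The event $E_t\setminus A$ contributes $O(\tau^3)$ by H\"older's inequality. Hence $\mathfrak r(2\tau)\le(2+C\tau^a)\,\mathfrak r(\tau)+C\tau^3$. Since $2+C\tau^a\le4$ except at boundedly many scales, \eqref{remainder} follows.

By \eqref{plain} and \eqref{remainder}, $\|\1_{E_{s+\tau}}(u_{s+\tau}-P_\tau u_s)\|_p\lesssim\tau^a$. Taking $p$ large, we see that the supremum of $\tau^{-a/2}\1_{E_{s+\tau}}\|u_{s+\tau}-P_\tau u_s\|$, over dyadic $\tau\ge\eps$ and $s\in\tau\bN\cap[0,T_0]$, has bounded moments. To get \eqref{holder}, split $[s,t]$ into dyadic intervals and use \eqref{within} for the last step.
\end{proof}

Consider $U_{s,t}=\1_{E_t}D\Xi_{s,t}(u_s)$ as an operator from $L^p(\cG_s;C^\gamma)$ to $L^p(\cG_t;C^\gamma)$. The next proof is the non-commutative sewing argument of \cite{FPM}.

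\begin{lemma}\label{products}
The products $\Pi_{s,t}=U_{t-\tau,t}\cdots U_{s,s+\tau}$ are bounded, uniformly in dyadic $\tau\ge\eps$ and in $s<t\le T_0$ in $\tau\bN$.
\end{lemma}
\begin{proof}
By \eqref{plain}, $\|U_{s,t}\|\le1+C(t-s)^a$. If $r-s=t-r=\tau'$ is dyadic, then $\|U_{r,t}U_{s,r}-U_{s,t}\|\le C\tau'^3$. Indeed, in the second line of \eqref{almost} we may replace $V$ by $u_r$, using \eqref{plain} with $k=2$, \eqref{remainder} and the conditional H\"older inequality. The complement of $A$ is again negligible.

Let $\mathfrak p(\tau')$ be the supremum of $\|\Pi_{s,s+\tau'}-U_{s,s+\tau'}\|$. Then $\mathfrak p(\tau)=0$ and, below a small fixed dyadic scale $\tau_0$,
\[
\mathfrak p(2\tau')\le(4+\mathfrak p(\tau'))\,\mathfrak p(\tau')+C\tau'^3\,.
\]
By induction $\mathfrak p(\tau')\le C\tau'^3\le1$ for $\tau'\le\tau_0$, so $\|\Pi_{s,s+\tau'}\|\le1+C'\tau'^a$. Any interval splits into boundedly many intervals of length $\max(\tau,\tau_0)$ and at most one of each smaller dyadic length. The product of the corresponding norms is bounded.
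\end{proof}

\begin{proposition}\label{compare}
There is $b>0$, independent of $R$ and $T_0$, such that
\[
\bP\Big(\sup_{t\le\zeta_R\wedge\tilde\zeta_R\wedge T_0}\|\tilde u_t-u_t\|>\eps^b\Big)\lesssim\eps^b\,.
\]
\end{proposition}
\begin{proof}
Choose a dyadic $\tau\ge\eps$ with $\tau^3\asymp\eps^\eta$, and let $w=\tilde u-u$. For $t\in\tau\bN$, let $B_t$ be the event that $E_t\cap\tilde E_t$ holds and $\|w_s\|\le\tau^{3/2}$ for all $s<t$ in $\tau\bN$. On $B_{s+\tau}$ we have $w_{s+\tau}=U_{s,s+\tau}w_s+e_s$, where, with $\Xi=\Xi_{s,s+\tau}$,
\[
e_s=\big[\tilde u_{s+\tau}-\tilde\Xi(\tilde u_s)\big]-\big[u_{s+\tau}-\Xi(u_s)\big]+(\tilde\Xi-\Xi)(\tilde u_s)+\big[\Xi(\tilde u_s)-\Xi(u_s)-D\Xi(u_s)w_s\big]\,.
\]
By \eqref{plain} and \eqref{remainder}, $\|\1_{B_{s+\tau}}e_s\|_p\lesssim\tau^3$. Since $w_0=0$, Lemma \ref{products} gives $\|\1_{B_t}w_t\|_p\lesssim\tau^2$. Taking $p=4$, the probability that $B_t$ holds and $\|w_t\|>\tau^{3/2}$ for some $t\le T_0$ in $\tau\bN$ is $O(\tau)$. Outside this event, and on $\Omega_\eps\cap\tilde\Omega_{\tilde\eps}$, \eqref{holder} bounds the supremum by $\tau^{3/2}+(H_\eps+\tilde H_{\tilde\eps})(2\tau)^{a/2}$. Markov's inequality concludes the proof.
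\end{proof}

\subsection{Passage to the limit}
\begin{proof}[Proof of Theorem \ref{main}]
Apply Proposition \ref{compare} to consecutive values of $\eps$. By Borel--Cantelli, almost surely and for all integers $R>\|u_0\|$ and $T_0$, both $\Omega_\eps$ and the bound $\eps^b$ hold for all small $\eps$. By Fatou's lemma we may also assume that $\liminf_\eps H_\eps<\infty$ for all $R,T_0$. Define
\[
\zeta=\sup\Big\{t\ge0\colon\ \liminf_{\eps\to0}\,\sup_{s\le t}\|u^\eps_s\|<\infty\Big\}\,.
\]
Suppose $\sup_{s\le t}\|u^\eps_s\|\le R-1$ for one sufficiently small $\eps$. As $\sum_{j\ge0}(2^{-j}\eps)^b<1$, induction shows that every finer approximation stays bounded by $R$ on $[0,t]$, and that consecutive ones differ by at most $(2^{-j}\eps)^b$. So $u^\eps$ converges at the stated rate on $[0,t]$ for every $t<\zeta$. The limit $u$ is adapted and continuous in $C(M)$. Proposition \ref{compare} with two mollifiers and $\tilde\eps=\eps$ shows in the same way that $(u,\zeta)$ does not depend on the mollifier.

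Suppose that $\zeta<\infty$ and $\|u_s\|\le R-3$ for $s\in\{0\}\cup[0,\zeta)$. Take $T_0>\zeta+2$, and $\delta\in(0,1)$ such that $H_\eps(3\delta)^{a/2}\le1$ along a subsequence. Let $s\ge0$ be a dyadic rational in $(\zeta-\delta,\zeta)$, or $s=0$ if $\zeta=0$. For small $\eps$ in the subsequence, \eqref{holder} gives $\|u^\eps_t\|\le R-1$ for $t\le(s+2\delta)\wedge\zeta_R$. Hence $\zeta_R>s+2\delta>\zeta$, which contradicts the definition of $\zeta$. This proves $\zeta>0$ and completes (a).

On the event in (b), $E_\tau$ holds for small $\eps$. By Theorem \ref{model} and Lemma \ref{weights}(i), the terms $\Phi^n_{0,\tau}(u_0)$ with $n\ge2$ are $O(\ell_\tau^{2\gamma+\kappa})$ in $L^p(\Omega;C(M))$. By \eqref{remainder}, so is the remainder. The term $\Phi^1_{0,\tau}(u_0)$ converges almost surely in $C^\gamma$, by the gain in Theorem \ref{model}. Its limit is the integral displayed in (b), because $\iint G\,\xi_\eps\to\iint G\,\xi$ in $L^2(\Omega)$ for every deterministic $G\in L^2(\bR_+\times M)$. Fatou's lemma gives (b).
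\end{proof}

\section{Identification of the limit}\label{sec:ident}
\subsection{The It\^o solution}
\begin{proof}[Proof of Theorem \ref{ident}(a)]
We first show by induction that $\bE\Phi^n_{0,T}$ has order $n$ with gain for all dyadic $T\ge\eps$. It vanishes for $n=1$, since $K=0$. For $n\ge2$, integrate first over the noise in $[\tau/2,\tau]$ in \eqref{Ftau}. This replaces the outer factor $\Phi^{n_0}$ of \eqref{chen} by its expectation. So $F_\tau$ has order $n$ with gain, and \eqref{mean} closes the induction. In particular $\|\bE\Phi^n_{0,\tau}(\phi)\|\lesssim\eps^\eta$ for $1\le n\le N$.

Fix a dyadic rational $t$, a function $\psi\in C(M)$, and a dyadic $\tau$ dividing $t$. Let
\[
A_s=\Big\{\limsup_{\eps\to0}\,\sup_{r\le s}\|u^\eps_r\|<R\Big\}\in\cG_s\,.
\]
By \eqref{remainder}, on $A_t\cap E_t$ we have, up to an error $O(\tau^2)$ in $L^2(\Omega)$,
\[
\langle u^\eps_t-P_tu_0,\psi\rangle=\sum_{n=1}^N\ \sum_{s\in\tau\bN,\ s<t}\1_{A_s\cap E_s}\big\langle\Phi^n_{s,s+\tau}(u^\eps_s),P_{t-s-\tau}\psi\big\rangle\,.
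\]
Let $n\ge2$. Given $\cG_s$, the summand has mean $O(\eps^\eta)$. By \eqref{poincare}, \eqref{malliavin} and Lemma \ref{weights}(i), it has variance $O(\tau^{1+2a})$. The sum over $s$ is therefore $O(\eps^\eta/\tau+\tau^a)$ in $L^2(\Omega)$. As $\eps\to0$, the term $n=1$ converges in $L^2(\Omega)$ to
\[
\sum_s\1_{A_s}\int_s^{s+\tau}\!\!\int_MP_{t-r}\psi\;\sigma(P_{r-s}u_s)\,\xi(\dd r,\dd z)\,.
\]
Let $\tau\to0$, using the continuity of $u$ and the It\^o isometry, and then let $R\to\infty$. We find that $u$ satisfies the mild It\^o equation on $[0,\zeta)$. Its local solution is unique because $\sigma$ is locally Lipschitz.
\end{proof}

\subsection{The Cole--Hopf solution}
For the linear equation, a symmetry makes the vector fields unnecessary.

\begin{lemma}\label{symmetric}
If $F$ is linear and symmetric with respect to $\dd x$, then Proposition \ref{sewing} holds with $F^\nabla$ replaced by zero.
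\end{lemma}
\begin{proof}
Only Step 2 changes. We must bound $\int\psi(x)F[f^x](x)\dd x$. Expanding the product $\psi^xf^x$ and using symmetry, we get
\[
\int F[\psi^xf^x](x)\,\dd x=2\int\psi f\,F1-2\int\psi\,Ff=-2\int\psi(x)F[f^x](x)\,\dd x\,.
\]
By \eqref{osc}, $|\psi^xf^x|_{\gamma,\ell,\rho_x^2}\lesssim o_\ell\psi(x)\,o_\ell f(x)$. Hence the left-hand side is bounded by a constant times $\int\Sigma\,o_\ell\psi\,o_\ell f\,\dd x$. This is the quantity estimated in Step 2, with $H=\psi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ident}(b)]
Take $m=1$, $K=0$ and $\sigma(z)=z$, and omit the terms $F^\nabla_\tau$ from \eqref{counter}. We claim that each $F_\tau$ is linear and symmetric, so that each $\cC^n$ is multiplication by a continuous function. Suppose this holds below order $n$. The flow over one step is then the exponential of $\eps(\Delta+V)$ for a bounded function $V$, so its Taylor coefficients are symmetric. The expected flow over several steps is a power of the expected flow over one step, and is symmetric as well. Thus $F_\eps$ and $F_\tau=\sum_{0<j<n}(\bE\Phi^j_{0,\tau/2})(\bE\Phi^{n-j}_{0,\tau/2})$ are symmetric, as claimed.

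By Lemma \ref{symmetric}, all the preceding proofs apply to this choice. We obtain $c_\eps\in C(M)$ such that the solutions of
\[
\partial_tZ^\eps=\Delta Z^\eps+(\xi_\eps-c_\eps)Z^\eps
\]
converge to the It\^o solution $Z$ on $[0,\zeta)$, for any initial condition in $C^\gamma$. By the usual Picard iteration and Kolmogorov's criterion \cite{Walsh,HY,FSY}, $Z$ is global and locally bounded in $C^\gamma$. Hence $\zeta=\infty$.

Strict positivity is proved in \cite{FSY}; we recall the argument of \cite{Mueller} for our initial condition $e^{h_0}$. The approximating equations preserve order, hence so does the limit. Let $S_j$ be the first time at which $\min Z\le2^{-j}\min Z_0$. If $S_j<\infty$, then by linearity and comparison $S_{j+1}-S_j$ is at least the time that the solution started from $1$ at $S_j$ needs to reach the value $1/2$. By the strong Markov property these times are independent, identically distributed and positive. So $S_j\to\infty$.

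It follows that $\log Z^\eps\to\log Z$ in $C^\gamma$, locally uniformly in time. Finally, for $\psi\in\cF$ the Leibniz and chain rules give
\[
-\cE(\psi/Z^\eps,Z^\eps)=-\cE(\psi,\log Z^\eps)+\int\psi\,\dd\Gamma(\log Z^\eps)\,.
\]
Testing with eigenfunctions of $\Delta$ shows that $\log Z^\eps$ is the mild solution $h^\eps$.
\end{proof}

\end{document}
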